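\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The integral Hodge conjecture for hyperk\"ahler manifolds]
{The integral Hodge conjecture for $1$-cycles on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hodge conjecture for $1$-cycles on every projective hyperk\"ahler manifold with $b_2\geq 6$, whatever its dimension and deformation type. More precisely, the integral Hodge classes in $H_2$, torsion included, are generated by rational curves. We also show that the conjecture fails for a Calabi--Yau fourfold with fundamental group $\Z/2$.
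\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth projective complex variety, and let $\Hdg(X)\subset H_2(X,\Z)$ be the group of classes on which all holomorphic $2$-forms integrate to zero. The integral Hodge conjecture for $1$-cycles predicts that $\Hdg(X)$ is generated by algebraic curves. Koll\'ar \cite{Trento} showed that it is false in general, and the problem is to find out which geometric conditions make it true.

Hu and Wu \cite{HW} have recently proved it for rationally connected varieties. The next case is Kodaira dimension zero. There, the conjecture holds for threefolds with a nonzero canonical form, by Voisin \cite{Voisin} and Totaro \cite{Totaro}. It fails for the product of an Enriques surface and a very general elliptic curve, by Benoist and Ottem \cite{BO}, and for very general principally polarized abelian varieties of dimension at least $4$, by Engel, de Gaay Fortman and Schreieder \cite{EGS}.

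This leaves the simply connected factors of the Beauville--Bogomolov decomposition: Calabi--Yau manifolds of dimension at least $4$, and hyperk\"ahler manifolds. Mongardi and Ottem \cite{MO} proved the conjecture for deformations of Hilbert schemes of $K3$ surfaces and of generalized Kummer varieties, using the geometry of these two models. Our main result needs no model.

\begin{thm}\label{main}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\geq 6$. Then $\Hdg(X)$ is generated by classes of rational curves. In particular, the integral Hodge conjecture for $1$-cycles holds on $X$.

If $\gamma\in\Hdg(X)$ is dual, for the Beauville--Bogomolov form, to an ample rational class, then $k\gamma$ is the class of a sum of rational curves for all integers $k\gg0$.
\end{thm}

All known hyperk\"ahler manifolds have $b_2\geq 7$, so the theorem covers them, including O'Grady's two types. We know of no earlier result of this kind that is independent of the deformation type.

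\begin{cor}\label{coro}
Let $Y$ be a product of Calabi--Yau threefolds that are simply connected and of projective hyperk\"ahler manifolds with $b_2\geq 6$. The integral Hodge conjecture for $1$-cycles holds on $Y$, and on every smooth projective variety whose maximal rationally connected quotient is birational to $Y$.
\end{cor}

Indeed, $H_2(Y,\Z)$ is the direct sum of the groups $H_2$ of the factors, to which Theorem \ref{main} or \cite{Voisin} applies. The second assertion follows from \cite[Theorem 1.2]{HW}. The fundamental group cannot be ignored here, even when it is finite and the canonical bundle is trivial:

\begin{prop}\label{fourfold}
There is a smooth projective fourfold $X$ with $K_X\simeq\sO_X$, with $H^i(X,\sO_X)=0$ for $0<i<4$ and with $\pi_1(X)=\Z/2$, on which the integral Hodge conjecture for $1$-cycles fails.
\end{prop}

Thus Voisin's theorem on Calabi--Yau threefolds does not extend to dimension $4$. Simply connected Calabi--Yau manifolds of dimension at least $4$ remain open.

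\vspace{1em}

Here is the plan of the proof of Theorem \ref{main}. We deform $X$ to a manifold with many Lagrangian fibrations $f:X\to\bP^n$. That this is possible rests on the recent solutions of the SYZ conjecture and of the conjectures on the base and on multiple fibres. These are preprints at the time of writing, and Theorem \ref{input} states what we use from them.

The singular fibres of one fibration provide rational curves that are horizontal for another. In Section \ref{fibrations}, we show that every homology class of the right degree is represented, up to vertical rational curves, by a $C^\infty$ section over a rational curve in $\bP^n$ transverse to the discriminant. Section \ref{twisting} is the heart of the paper. We deform a horizontal rational curve into small twists of the fibration, and bring it back to $X$ by a multiplication map. A first application of this procedure removes all tangencies with the discriminant. A second one changes the homology class in a prescribed way. In Section \ref{proof}, we assemble the resulting curves into trees, which deform back to the original manifold by the criterion of Section \ref{divisors}. Section \ref{quotient} proves Proposition \ref{fourfold}.

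Several ingredients have precedents. Combining twists with multiplication maps is an idea of Bogomolov and Tschinkel \cite{BT} for elliptic $K3$ surfaces. Making a smooth section holomorphic by twisting appears in \cite{BDV}. Reaching a given class modulo $k$ for large $k$ is modelled on the density argument of Green used in \cite{Voisin,Totaro}. The deformation of rational curves along their Hodge locus is due to Ran \cite{Ran}; see \cite{AV15,CMP}, and \cite{BHT,MP} for reducible curves. Picard lattices without short negative vectors were used in \cite{AV17}.

\section{Uniruled divisors}\label{divisors}

Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$, with symplectic form $\sigma$. Let $q$ be the Beauville--Bogomolov form on $\Lambda=H^2(X,\Z)$. The dual of $\gamma\in H_2(X,\Z)$ is the class $\bar\gamma\in\Lambda_\Q$ such that $q(\bar\gamma,\alpha)=\alpha\cdot\gamma$ for all $\alpha$. Fix a countable algebraically closed field $\Bbbk\subset\C$ over which $X$ is defined, together with the fibrations and the subsets $Z$ of Section \ref{fibrations}. A point of a $\Bbbk$-variety is \emph{generic} if it lies on no proper $\Bbbk$-subvariety.

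Let $D\subset X$ be a uniruled prime divisor. As $X$ is not uniruled, $D$ is the locus swept out by a component of $\Mor(\bP^1,X)$, so it is defined over $\Bbbk$. Let $\pi:\widetilde D\to Y$ be the maximal rationally connected fibration of a suitable resolution of $D$. The pullback of $\sigma$ to $\widetilde D$ comes from a form $\sigma_Y$ on $Y$. Since $\sigma^{n-1}$ does not vanish on a hypersurface, $\dim Y=2n-2$ and the general fibre of $\pi$ is $\bP^1$.

A \emph{leaf} of $D$ is a map $C:\bP^1\to X$ parametrizing the fibre of $\pi$ over a generic point of $Y$. Any rational curve through a generic point of $D$ is the image of a leaf. The leaves have a common class $R_D\in\Hdg(X)$. For $\alpha\in H^{1,1}(X)$, one has
$$\int_D\alpha\,(\sigma\bar\sigma)^{n-1}=(\alpha\cdot R_D)\int_Y(\sigma_Y\bar\sigma_Y)^{n-1},$$
so that $\bar R_D$ is a positive multiple of $[D]$, by Fujiki's formula. We let $G\subset\Hdg(X)$ be the subgroup generated by all the classes $R_D$.

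\begin{lem}\label{meet}
Let $x$ be a point on a leaf of $D$.
\begin{enumerate}[(i)]
\item If $x$ lies on a uniruled divisor $D'\neq D$, the number of leaves of $D'$ through $x$, up to parametrization, is finite and nonzero.
\item If $f:X\to\bP^n$ is a Lagrangian fibration and $Z\subset\bP^n$ is closed of codimension $\geq2$, both defined over $\Bbbk$, then $f(x)\notin Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the $\Bbbk$-closure of $x$, and suppose that $W\neq D$. The $\Bbbk$-closure of a suitable preimage of $x$ in $\widetilde D$ dominates $Y$. Hence $\dim W=2n-2$ and $\sigma^{n-1}|_W\neq0$.

In case (i), the form $\sigma^{n-1}$ is nonzero on the $\Bbbk$-closure of any preimage of $x$ in $\widetilde D'$. This closure therefore dominates $Y'$ and has dimension $2n-2$. So the preimages of $x$ are finite in number and lie over generic points of $Y'$.

In case (ii), recall that all components of all fibres of $f$ are Lagrangian \cite{Mat}. If $f(x)\in Z$, then $W$ is a component of $f^{-1}(Z)$. It is then coisotropic of codimension $2$, and $\sigma^{n-1}|_W=0$, which is absurd.
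\end{proof}

Two noncontracted components of a stable map are \emph{adjacent} if they meet or are joined by contracted components. A \emph{tree of leaves} is a genus zero stable map to $X$ such that:
\begin{itemize}
\item the noncontracted components are leaves, and adjacent ones belong to different divisors;
\item the contracted components are disjoint and have three nodes each.
\end{itemize}

\begin{prop}\label{trees}
A tree of leaves deforms to every small deformation of $X$ on which its class remains Hodge.
\end{prop}

\begin{proof}
Let $g$ be a tree of leaves, and let $g'$ be a generic point of a component $M$ of the space of stable maps to $X$ that contains $g$. Each component $C'$ of $g'$ specializes to a connected subcurve of $g$. If $C'$ is not contracted, it sweeps out an irreducible $\Bbbk$-subvariety of $X$, different from $X$. This subvariety contains the leaves in the subcurve, hence their divisors. So the subcurve contains exactly one leaf, and $C'$ is a leaf of the same divisor. It follows that $g'$ is again a tree of leaves. By Lemma \ref{meet}(i), one of its leaves determines $g'$ up to finitely many choices. Thus $\dim M\leq 2n-2$.

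We conclude by Ran's argument (see \cite[Proposition 3.1]{CMP}). The space of genus zero stable maps to the fibres of the Kuranishi family has dimension at least $2n-3+\dim\mathrm{Def}(X)$ at $g$. It lies over the Hodge locus of the class of $g$, which is a smooth hypersurface. As its fibre at $g$ has dimension at most $2n-2$, it covers a neighbourhood of the origin in this hypersurface.
\end{proof}

\section{Lagrangian fibrations}\label{fibrations}

\begin{thm}\label{input}
Let $L\in\Lambda$ be a primitive nef class with $q(L)=0$. There is a Lagrangian fibration $f:X\to\bP^n$ with $L=f^*\sO(1)$.
\end{thm}

The semiampleness of $L$ is the SYZ conjecture, proved by OpenAI \cite{OAI1} and by Engel and Mauri \cite{EM}. The base is $\bP^n$ by \cite{OAI2}. The class $f^*\sO(1)$ is primitive if there are no multiple fibres in codimension one \cite{KV19}, and this always holds \cite{Kim,KV26}.

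In this section and the next, we assume that $n\geq2$ and that
\begin{equation}\label{round}
\text{the K\"ahler cone of $X$ is its positive cone.}
\end{equation}
We fix $L$ and $f$ as in Theorem \ref{input}.

By \eqref{round}, every prime divisor $D$ lies in the closed positive cone. So either $q(D,L)>0$, or $D$ is a multiple of $L$. In the second case, the multiple is integral, and $D$ is a pullback from $\bP^n$. We call $D$ and its leaves \emph{horizontal} in the first case and \emph{vertical} in the second. The horizontal divisors are those that dominate $\bP^n$, and the pullback of a prime divisor of $\bP^n$ is prime. Let $N\subset G$ be the subgroup generated by vertical leaves.

Let $\Delta\subset\bP^n$ be the reduced discriminant hypersurface, of degree $\delta$. Its general fibre is reduced, by what precedes. Such fibres are described by Hwang and Oguiso \cite[Theorems 1.3 and 1.4, Proposition 2.2]{HO}. Their results give a closed subset $Z\subset\Delta$, of codimension $\geq2$ in $\bP^n$ and containing $\mathrm{Sing}\,\Delta$, such that the following holds for $b\in\Delta\setminus Z$.
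\begin{enumerate}[(F1)]
\item The fibre $X_b$ is reduced. Its normalization is a disjoint union of $\bP^1$-bundles over abelian $(n-1)$-folds, whose fibres have the classes of vertical leaves. Its singular locus is a disjoint union of abelian $(n-1)$-folds. The preimage of this locus in the normalization is \'etale over it, and over the bases of the bundles.
\item Near a singular point of $X_b$, there are coordinates in which $\Delta$ is the first coordinate hyperplane and $f=(F(x,y),t_2,\dots,t_n)$. Here $F$ is one of the singularities of a reduced Kodaira fibre: $xy$, $y^2-x^3$, $y^2-x^4$ or $x^3-y^3$.
\end{enumerate}
For (F2), one uses the Hamiltonian flows of $t_2,\dots,t_n$ to split off a smooth factor, and then the triviality of equisingular families of simple singularities. We write $\Gamma$ for the local system $H_1(X_b,\Z)$ on $\bP^n\setminus\Delta$.

\begin{lem}\label{vertical}
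For all $b\notin Z$, the image of $H_2(X_b,\Z)$ in $H_2(X,\Z)$ is contained in $N$. Moreover $\delta\geq2n$.
\end{lem}

\begin{proof}
Let $b\in\Delta\setminus Z$, and let $A$ be a nearby smooth fibre. By (F1), $X_b$ has the homotopy type of a graph of spaces. Its vertex spaces are tori and $\bP^1$-bundles over tori, and its edge spaces are $\pi_1$-injective tori. The universal cover is a tree of spaces with contractible edge spaces. So the image of $\pi_2(X_b)$ in $H_2(X_b,\Z)$ is generated by the fibres of the $\bP^1$-bundles.

Since $X_b$ is reduced, $H_1(A,\Z)\to\pi_1(X_b)$ is onto. Its kernel $V_b$, the group of vanishing cycles, has rank at most $2$, because $\pi_1(X_b)$ contains $\Z^{2n-2}$. Hopf's theorem gives an exact sequence
$$\pi_2(X_b)\to H_2(X_b,\Z)\to\textstyle\bigwedge^2\pi_1(X_b)\to0.$$
Hence $H_2(X_b,\Z)$ is generated by the $\bP^1$'s and by $H_2(A,\Z)=\bigwedge^2H_1(A,\Z)$, and $V_b\wedge H_1(A,\Z)$ maps into $N$.

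To prove the first assertion, it remains to see that the groups $V_b$, transported along all paths, generate $H_1(A,\Z)$. A character that kills them is monodromy invariant, and defines a section of $R^1f_*\Q/\Z$ over $B^\circ=\bP^n\setminus Z$. Set $X^\circ=f^{-1}(B^\circ)$, whose complement has codimension $\geq2$. In the exact sequence
$$H^1(X^\circ,\Q/\Z)\to H^0(B^\circ,R^1f_*\Q/\Z)\to H^2(B^\circ,\Q/\Z)\to H^2(X^\circ,\Q/\Z),$$
the first group vanishes, and the last map is injective because $L$ is primitive. So the character is trivial.

Finally, restrict $\Gamma_\Q$ to a general line, and let $j$ be the inclusion of the complement of $\Delta$. There are no invariants or coinvariants, since $b_1(X)=0$. Each local monodromy is trivial on a subspace of codimension at most $2$. Therefore $0\geq\chi(\bP^1,j_*\Gamma_\Q)\geq4n-2\delta$.
\end{proof}

Let $T_e$ be the space of degree $e$ maps $\varphi:\bP^1\to\bP^n\setminus Z$ whose image is not contained in $\Delta$. It is smooth and irreducible, of dimension $(n+1)e+n$. For $\varphi\in T_e$, set $\Sigma=\varphi^{-1}(\Delta)$, write $\varphi^*\Delta=\sum_{p\in\Sigma} k_p\,p$, and define
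$$\tau(\varphi)=\sum_{p\in\Sigma}(k_p-1)=\delta e-\#\Sigma.$$
The function $\tau$ is upper semicontinuous, and vanishes exactly on the maps transverse to $\Delta$. A \emph{lift} of $\varphi$ is a $C^\infty$ map $s:\bP^1\to X$ with $f\circ s=\varphi$. If $\tau(\varphi)=0$, then $f$ is a submersion along any lift.

\begin{lem}\label{lifts}
Let $\varphi\in T_e$ be such that $\tau(\varphi)=0$.
\begin{enumerate}[(i)]
\item Any $\gamma\in H_2(X,\Z)$ with $L\cdot\gamma=e$ is congruent modulo $N$ to the class of a lift of $\varphi$.
\item Let $s,s',s_1,s_2$ be lifts. Suppose that, outside small discs around $\Sigma$, the section $s'$ is homotopic to $s+k(s_1-s_2)$. Then $[s']\equiv[s]+k([s_1]-[s_2])$ modulo $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y=X\times_{\bP^n}\bP^1$, which is smooth. We first show that $\gamma$ comes from $H_2(Y,\Z)$.

Take a general flag of linear subspaces $B_1\subset\dots\subset B_n=\bP^n$. Set $Y_j=f^{-1}(B_j)$ and $W_j=Y_j\setminus Y_{j-1}$. By duality,
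$$H_2(Y_j,Y_{j-1};\Z)=H^{2n+2j-2}(W_j,\Z).$$
Apply Artin's vanishing theorem to the Leray spectral sequence of $W_j\to\C^j$. It shows that this group is zero for $j\geq3$, and equal to $H^2(\C^2,R^{2n}f_*\Z)$ for $j=2$. The trace map $R^{2n}f_*\Z\to\Z$ has kernel supported on an affine curve, and cokernel supported on a finite set. So the group vanishes for $j=2$ as well. Thus $H_2(Y_1,\Z)\to H_2(X,\Z)$ is onto.

Suppose now that $\varphi$ is a cover of $B_1$ whose branch points lie in a small disc disjoint from $\Delta$. A class of degree $0$ in $H_2(Y_1,\Z)$ can be represented over the complement of this disc, hence lifts to $Y$. The transfer of a class of degree $1$ has $L$-degree $e$. So the image of $H_2(Y,\Z)$ contains all classes of $L$-degree divisible by $e$. This image is the same for all $\varphi$ with $\tau(\varphi)=0$, because these form a connected family of smooth varieties $Y$. We may thus view $\gamma$ as a class on $Y$, of degree $1$ over $\bP^1$.

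Let $U\subset\bP^1$ be the complement of small open discs $D_p$ around the points of $\Sigma$. By Lemma \ref{vertical}, the kernel of $H_2(Y,\Z)\to H_2(Y_U,\partial Y_U;\Z)$ maps into $N$. The Serre spectral sequence of the torus bundle $Y_U\to U$ gives
$$0\to H^1(U,\varphi^*\Gamma)\to H_2(Y_U,\partial Y_U;\Z)\to\Z\to0.$$
Homotopy classes of sections over $U$ form a torsor under $H^1(U,\varphi^*\Gamma)$, which is thereby identified with the set of classes of degree $1$. This proves (ii). It also gives a section $s$ over $U$ with the same relative class as $\gamma$.

It remains to extend $s$ over each $D_p$. The relative homology $H_2(Y_{D_p},\partial Y_{D_p};\Z)$ is generated by holomorphic sections $s_j$ over $D_p$, one through each component of the fibre. Write the image of $\gamma$ as $\sum c_j[s_j]$, where $\sum c_j=1$. The combination $\sum c_js_j$, formed in the smooth fibres, is a meromorphic section, so it extends over $D_p$. Its boundary loop is homologous to that of $s$. Sections over a circle are classified up to homotopy by their homology class, so the two loops are homotopic through sections. This proves (i).
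\end{proof}

If $C$ is a horizontal leaf of degree $e=L\cdot C$, then $f\circ C\in T_e$, by Lemma \ref{meet}(ii).

\begin{lem}\label{free}
Let $C$ be a horizontal leaf of degree $e$, and let $\varphi=f\circ C$. Then $\tau(\varphi)\leq(n+1)e$. The locus $\{\tau\geq\tau(\varphi)\}\subset T_e$ has codimension $\tau(\varphi)$ at $\varphi$.
\end{lem}

\begin{proof}
Let $z$ be a local equation of $\Delta$. Let $\mathcal K\subset\varphi^*T_{\bP^n}$ be the subsheaf of those $\xi$ for which $dz(\xi)$ vanishes to order $k_p-1$ at each $p\in\Sigma$. It has colength $\tau(\varphi)$. The contact orders $k_p$ are constant among the leaves near $C$, since $C$ is generic. So deformations of $C$ give sections of $\mathcal K$. They generate $\mathcal K$ at a general point, because the leaves sweep out a divisor that dominates $\bP^n$.

Hence $\deg\mathcal K\geq0$, which is the first assertion, and $H^1(\bP^1,\mathcal K)=0$. The latter says that the $k_p-1$ equations expressing that each contact point does not split have independent differentials at $\varphi$.
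\end{proof}

\section{Twisting a rational curve}\label{twisting}

A covector $\xi\in T^*_b\bP^n$ defines, through $\sigma$, a vector field along $X_b$. Let $\exp(\xi)$ be its flow at time $1$. This is a holomorphic action of the vector bundle $\Omega_{\bP^n}$ on $X$ over $\bP^n$. It is locally free where $f$ is a submersion. On the smooth fibres, it is transitive with kernel $\Gamma$. The local sections of $\Gamma\subset\Omega_{\bP^n}$ are closed $1$-forms.

Fix $\varphi\in T_e$ and a finite cover of $\bP^1$ by small discs $U_i$. By a \emph{cocycle}, we mean a \v Cech cocycle $v=(v_{ij})$ of holomorphic sections of the pullback of $\Omega_{\bP^n}$, where $v_{ij}$ is defined near the graph of $\varphi|_{\overline U_i\cap\overline U_j}$ in $\bP^1\times\bP^n$. For $\varphi'$ near $\varphi$, it restricts to a class in $H^1(\bP^1,\varphi'^*\Omega_{\bP^n})$. Let $\tr(v,\varphi')$ be the image of this class in $H^1(\bP^1,\Omega_{\bP^1})=\C$. We call $v$ \emph{null} if $\tr(v,\varphi')=0$ for all $\varphi'$ near $\varphi$.

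A \emph{$v$-twisted map} over $\varphi'$ is a family $u=(u_i)$ of holomorphic maps $u_i:U_i\to X$ such that
$$f\circ u_i=\varphi'\quad\text{and}\quad u_i=\exp(v_{ij})\,u_j.$$
Write $v_{ij}=w_j-w_i$, with $C^\infty$ sections $w_i$ of $\varphi'^*\Omega_{\bP^n}$. The maps $\exp(w_i)u_i$ glue to a lift $\tilde u$ of $\varphi'$, which we call a \emph{smoothing} of $u$. The action being Hamiltonian, $\tilde u^*\sigma=\pm\bar\partial\langle w_i,d\varphi'\rangle$. With a suitable normalization of the trace, it follows that
\begin{equation}\label{period}
\int_{\bP^1}\tilde u^*\sigma=\tr(v,\varphi').
\end{equation}

\begin{lem}\label{moduli}
Let $C$ be a horizontal leaf and let $\varphi=f\circ C$. Let $\sA$ be a finite-dimensional vector space with a linear map to the null cocycles. Let $\sM$ be the germ at $(0,C)$ of the analytic space of pairs $(v,u)$, where $v\in\sA$ and $u$ is a $v$-twisted map.
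\begin{enumerate}[(i)]
\item Each component of $\sM$ has dimension $2n+1+\dim\sA$ and maps openly to $\sA$, with fibres of pure dimension $2n+1$.
\item For a suitable $t\in U_i\setminus\Sigma$, the map $u\mapsto u_i(t)$ has generic rank at least $2n-1$ on each component of each fibre of $\sM\to\sA$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be a small neighbourhood of the graph of $\varphi$, and let $W_i$ be its part over $U_i$. Glue the manifolds $W_i\times_{\bP^n}X$ by means of $\exp(v_{ij})$. We get a manifold with a submersion to $\bP^1$, depending holomorphically on $v$, whose sections are the $v$-twisted maps.

Let $v^0$ be the cocycle of logarithmic derivatives of the transition functions of $\sO_{\bP^n}(1)$. Its trace is a nonzero constant. Perform the above construction over $\sA\oplus\C v^0$. The normal bundle of the section $C$ is $C^*T_X$, of Euler characteristic $2n$. So each component of the relative space of sections has dimension at least $2n+\dim\sA+1$ at $(0,C)$. Any twisted map near $C$ has a smoothing homotopic to $C$, on which $\sigma$ integrates to zero. By \eqref{period}, this whole space lies over $\sA$, and so it is $\sM$.

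Every component of $\Mor(\bP^1,X)$ through $C$ sweeps out the divisor $D$ of $C$, so its generic point is a leaf. The fibre of $\sM$ over $0$ thus has dimension $(2n-2)+3$. This gives (i).

Choose $t$ so that $C(t)$ is a generic point of $D$. The fibre of $(v,u)\mapsto(v,u_i(t))$ through $(0,C)$ has dimension $2$. The nearby fibres have dimension at most $2$, which gives (ii).
\end{proof}

To return from twisted maps to maps, fix a general complete intersection $H\subset X$ of dimension $n$, and let $m$ be its degree over $\bP^n$. For $k\geq 1$ and for $x,y$ in a general fibre $X_b$, set
$$\Psi_k(y,x)=y+k\,(m\,x-H\cap X_b),$$
where a zero-cycle of degree $0$ acts by translation. This defines a rational map $X\times_{\bP^n}X\dashrightarrow X$. It is a morphism over $\bP^n\setminus\Delta$, as the fibres there contain no rational curves. It satisfies
\begin{equation}\label{equivariance}
\Psi_k(\exp(v)y,\exp(w)x)=\exp(v+kmw)\,\Psi_k(y,x).
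\end{equation}
We will apply to twisted maps either $x\mapsto\Psi_k(x,x)$, or $x\mapsto\Psi_k(s(f(x)),x)$ for a local section $s$ of $f$. The resulting maps on the discs $U_i$ are meromorphic, hence holomorphic. Both transformations are \'etale over $\bP^n\setminus\Delta$. Lemma \ref{moduli}(ii) then has the following consequence.

\smallskip
\noindent$(\ast)$ \emph{Suppose that these maps glue to a morphism $\bP^1\to X$ for all $u$ in a fibre of $\sM\to\sA$. For $u$ very general in any component of the fibre, this morphism is a finite cover of a horizontal leaf.}
\smallskip

Indeed, the morphism has degree $e>0$, and its image passes through a point whose $\Bbbk$-closure has dimension at least $2n-1$.

\begin{prop}\label{transverse}
If there is a horizontal leaf of degree $e$, there is a horizontal leaf $C$ of degree dividing $e$ such that $\tau(f\circ C)=0$.
\end{prop}

\begin{proof}
Among the horizontal leaves of degree dividing $e$, choose $C$ so that $\tau=\tau(\varphi)$ is minimal, where $\varphi=f\circ C$. We may assume that $C$ has degree $e$. Suppose that $\tau>0$. Choose the discs so that each point of $\Sigma$ lies in only one $\overline U_i$.

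\smallskip
\emph{Step 1. The twists.} Let $j:\bP^1\setminus\Sigma\to\bP^1$ be the inclusion, and write $\Gamma$ for $\varphi^*\Gamma$. A \v Cech cocycle with values in $j_*\Gamma$ extends flatly to a cocycle $\nu$ in the above sense, with $\exp(\nu_{ij})=\mathrm{id}$. As the $\nu_{ij}$ are closed forms, $\tr(\nu,\varphi')$ does not depend on $\varphi'$. By \eqref{period}, it is the integral of $\sigma$ over the $2$-cycle of $X$ attached to $\nu$. Let $\sA_\Z$ be the group of such cocycles with zero trace, and let $\sA=\sA_\Z\otimes\C$.

Let $g:\mathcal Y\to\bP^1$ be a resolution of $X\times_{\bP^n}\bP^1$. Let $\mathcal N$ be the N\'eron model of the Albanese variety of its generic fibre, and let $\sL$ be the Lie algebra of $\mathcal N$. Away from $\Sigma$, one has $\sL=\varphi^*\Omega_{\bP^n}$. By Zucker's theory \cite{Zucker}, $H^1(\bP^1,j_*\Gamma_\Q)$ is a Hodge structure of weight $0$. It is the group of classes of degree $0$ in $H_2(\mathcal Y,\Q)$, modulo those supported on fibres, and the map to $H^1(\bP^1,\sL)$ is the projection onto its $(-1,1)$-part.

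By Lemma \ref{vertical}, we obtain a morphism of Hodge structures
$$H^1(\bP^1,j_*\Gamma_\Q)\to H_2(X,\Q)/\Hdg(X)_\Q.$$
Its kernel consists of the classes with zero trace. Since $h^{2,0}(X)=1$, we conclude that
\begin{equation}\label{codim}
\text{the image of $\sA$ in $H^1(\bP^1,\sL)$ has codimension at most $1$.}
\end{equation}

\smallskip
\emph{Step 2. The degree of $\sL$.} The relative dualizing sheaf of $X\times_{\bP^n}\bP^1$ is the pullback of $\sO_{\bP^1}((n+1)e)$. By (F2), the singularities of this variety over $p\in\Sigma$ are products of a smooth germ with a surface $F(x,y)=t^{k_p}$. Give $F$ weight $1$, so that the weights of $x$ and $y$ add up to at least $2/3$. The product of $t^{\lfloor k_p/3\rfloor}$ and of a generator of the dualizing sheaf then has positive weight. It therefore extends to the resolution.

Moreover, $g_*\omega_{\mathcal Y/\bP^1}\subset\det\sL^\vee$. Indeed, $\mathcal N$ is smooth and birational to $\mathcal Y$ over $\bP^1$, so that holomorphic top forms on $\mathcal Y$ are holomorphic on $\mathcal N$. As $\lfloor k/3\rfloor\leq(k-1)/2$ for all $k\geq1$, we get
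\begin{equation}\label{chi}
\chi(\bP^1,\sL)\leq n-(n+1)e+\tau/2.
\end{equation}

\smallskip
\emph{Step 3. The base curve moves.} Let $\sM$ be as in Lemma \ref{moduli}. Consider the fibre of $\sM\to T_e$ over $\varphi$, and let $(v,u)$ be a point of it. Outside small discs around $\Sigma$, we have $u_i=\exp(w_i)C$ for a unique small $w_i$. The difference $u_i-C$ is a section of $\mathcal N$ over $U_i$. A section of a N\'eron model over a disc that has a logarithm on a circle around the singular point is an exponential over the disc, and any such logarithm extends. So $w_i\in\sL(U_i)$.

The fibre thus injects holomorphically into the vector space of pairs $(v,(w_i))$ with $w_i\in\sL(U_i)$ and $w_i-w_j=v_{ij}$. By \eqref{codim}, its dimension is at most $\dim\sA+1+\chi(\sL)$. By \eqref{chi} and Lemma \ref{moduli}(i), any analytic germ in $T_e$ that contains the image of a component $\sM_1$ of $\sM$ has dimension at least
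$$2n-\chi(\sL)\geq\dim T_e-\tau/2>\dim T_e-\tau.$$
By Lemma \ref{free}, the points of $\sM_1$ whose base curve $\varphi'$ satisfies $\tau(\varphi')\geq\tau$ form a proper analytic subset.

\smallskip
\emph{Step 4. Untwisting.} By Lemma \ref{moduli}(i), there is a finite surjective map of germs $\sM_1\to\sA\times\C^{2n+1}$ over $\sA$. The elements $\nu/(1+km)$, with $\nu\in\sA_\Z$ and $k\geq1$, are dense in the real form $\sA_\Z\otimes\R$ of $\sA$. So no proper analytic subset of $\sM_1$ contains all the fibres over these elements. We can therefore find $(v,u)\in\sM_1$ with $v=\nu/(1+km)$ and $\tau(\varphi')<\tau$.

By \eqref{equivariance}, the maps $\Psi_k(u_i,u_i)$ are twisted by $\nu$, so they glue. After moving $u$ slightly in its fibre, $(\ast)$ shows that the resulting morphism covers a horizontal leaf $C'$. The degree of $C'$ divides $e$, and $\tau(f\circ C')\leq\tau(\varphi')<\tau$. This contradicts the choice of $C$.
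\end{proof}

\begin{prop}\label{generate}
Assume that $G$ has finite index in $\Hdg(X)$, and that there is a horizontal leaf of degree $e$. Then $G$ contains every $\gamma\in\Hdg(X)$ such that $e$ divides $L\cdot\gamma$.
\end{prop}

\begin{proof}
By Proposition \ref{transverse}, we may assume that the leaf $C$ of degree $e$ lies over a map $\varphi$ with $\tau(\varphi)=0$. Adding a multiple of $[C]$ to $\gamma$, we may assume that $L\cdot\gamma=e$. Lemma \ref{lifts}(i) gives a lift $s$ of $\varphi$ with $[s]\equiv\gamma$ modulo $N$. In particular, $\int s^*\sigma=0$.

As $f$ is a submersion along $s$, we can choose small discs $U_i$ and holomorphic sections $s_i$ of $f$ near $\varphi(\overline U_i)$ such that $s=\exp(w_i)(s_i\circ\varphi)$, with $w_i$ small and $C^\infty$. The action being locally free along $s$, the differences $w_j-w_i$ extend uniquely to a cocycle $v$ with $s_i=\exp(v_{ij})s_j$. For every $\varphi'$ near $\varphi$, the family $(s_i\circ\varphi')$ is a $v$-twisted map. It has a smoothing $\tilde s$ close to $s$. So $v$ is null, by \eqref{period}.

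Apply Lemma \ref{moduli} to $\sA=\C v$. Let $k$ be a large multiple of the index of $G$. There is a $(-v/km)$-twisted map $u$ close to $C$, over some $\varphi'$ close to $\varphi$. By \eqref{equivariance}, the maps $\Psi_k(s_i\circ\varphi',u_i)$ glue to a morphism $s':\bP^1\to X$. By $(\ast)$, we may choose $u$ so that $[s']\in G$.

It remains to compute $[s']$. Smooth $u$ using $-1/km$ times the cochain used for $\tilde s$. This gives a lift $\tilde u$ close to $C$. Outside small discs around $\Sigma$, we have
$$s'=\Psi_k(\tilde s,\tilde u)=\tilde s+k\,(\Psi_1(\tilde u,\tilde u)-\tilde u).$$
The holomorphic lift $C_1=\Psi_1(C,C)$ of $\varphi$ does not depend on $k$. It deforms to a lift of $\varphi'$ that is close to $\Psi_1(\tilde u,\tilde u)$ outside these discs. Lemma \ref{lifts}(ii), applied to $\varphi'$, yields
$$[s']\equiv\gamma+k([C_1]-[C])\pmod N.$$
The class $[C_1]-[C]$ is Hodge, so $k([C_1]-[C])\in G$. Hence $\gamma\in G$.
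\end{proof}

\section{Proof of the main theorem}\label{proof}

We use the following result of Amerik and Verbitsky \cite{AV15,AV20}. For each deformation type with $b_2\geq5$, there is an integer $c\geq 1$ such that \eqref{round} holds whenever no integral $(1,1)$-class $\alpha$ satisfies $-c\leq q(\alpha)<0$. The next lemma is the only place where we need $b_2\geq6$.

\begin{lem}\label{lattice}
Assume that $b_2\geq6$. Let $h\in\Lambda$ be such that $q(h)>0$, and let $\ell$ be a prime. Every negative definite plane in $h^\perp\otimes\R$ is a limit of rational planes $\Pi\subset h^\perp\otimes\Q$ such that, for $S=\Lambda\cap(\Q h\oplus\Pi)$:
\begin{enumerate}[(i)]
\item $S$ contains a nonzero isotropic vector;
\item $\Pi\otimes\Q_\ell$ contains a nonzero isotropic vector;
\item no $\alpha\in S$ satisfies $-c\leq q(\alpha)<0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a prime $p\neq\ell$ with $p\equiv-1$ modulo $8\,c!\,q(h)\,|\mathrm{disc}\,\Lambda|$. By quadratic reciprocity, $q(h),1,\dots,c$ are nonzero squares modulo $p$, while $-1$ is not a square.

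The space $h^\perp\otimes\Q$ is indefinite of rank at least $5$. It is therefore isotropic, and contains a hyperbolic plane $\Pi_\ell$ over $\Q_\ell$. The lattice $h^\perp\otimes\Z_p$ is unimodular, so it contains two orthogonal hyperbolic pairs $(e_1,f_1)$ and $(e_2,f_2)$. Let $\Pi_p$ be the plane spanned by $e_1$ and $e_2+pf_1$. It is hyperbolic over $\Q_p$, and its reduction modulo $p$ is totally isotropic.

The given real plane, $\Pi_\ell$ and $\Pi_p$ all have a basis $(x,y)$ with $q(x)=-q(h)$. The quadric $q(x)=-q(h)$ in $h^\perp\otimes\Q$ has a rational point, hence satisfies weak approximation. Let $\Pi$ be spanned by a rational pair $(x,y)$ that satisfies this equation and is close to the three local ones. Then $h+x$ is isotropic, and (ii) holds. Modulo $p$, the values of $q$ on $S$ are $q(h)$ times squares, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
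For $K3$ surfaces, the theorem follows from the Lefschetz $(1,1)$ theorem and the Bogomolov--Mumford theorem \cite{MM}. So let $X_0$ be as in the statement, of dimension $2n\geq4$. Every element of $\Hdg(X_0)$ is a difference of two classes with ample duals. Fix such a class $\gamma$ and a prime $\ell$. It suffices to show that $k\gamma$ is a sum of rational curves for some $k>0$ prime to $\ell$. Indeed, the integers $k$ for which $k\gamma$ is such a sum then form a semigroup with greatest common divisor $1$.

\smallskip
\emph{Step 1. A deformation.} Let $h\in\Lambda$ be the primitive positive multiple of $\bar\gamma$. Apply Lemma \ref{lattice} to a plane in $H^{1,1}(X_0,\R)\cap h^\perp$. The lattice $S^\perp$ has rank at least $3$. By the local Torelli theorem, there is a small deformation $X$ of $(X_0,h)$ whose Picard lattice is exactly $S$. It satisfies \eqref{round}.

We will construct a tree of leaves on $X$ of class $k\gamma$, with $k$ prime to $\ell$. This is enough. By Proposition \ref{trees}, the tree deforms over an open subset of the Hodge locus of $\gamma$ in $\mathrm{Def}(X_0)$. This locus is smooth and connected, and the relative space of stable maps of class $k\gamma$ is proper over it. So $k\gamma$ is also represented by a genus zero stable map on $X_0$.

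The isotropic lines of $S$ are the rational points of a conic, which satisfies weak approximation. By Theorem \ref{input}, each of them gives a Lagrangian fibration. By Lemma \ref{vertical}, this fibration has singular fibres, hence vertical leaves, and their duals span the given line. In particular, $G$ has finite index in $\Hdg(X)$.

\smallskip
\emph{Step 2. Two fibrations.} Fix a vertical leaf $C_0$ of one of these fibrations. Let $L_\infty$ be a nonzero isotropic vector of $\Pi\otimes\Q_\ell$. It is not proportional to the dual of $C_0$, so $L_\infty\cdot C_0\neq0$. Choose a primitive nef isotropic class $L\in S$ whose line is $\ell$-adically very close to that of $L_\infty$, and let $f$ be its fibration. The $\ell$-adic valuation of $L\cdot C_0$ stays bounded, while that of $d=q(h,L)>0$ becomes as large as we wish. By Proposition \ref{generate},
\begin{equation}\label{inG}
k_0\gamma\in G\quad\text{for some $k_0>0$ prime to $\ell$.}
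\end{equation}

The plane spanned by $h$ and $L$ contains a second primitive nef isotropic class $L'$, given by $2dh-q(h)L=aL'$ for an integer $a>0$. Let $f'$ be its fibration, and set $d'=q(h,L')$. If $i$ is the divisibility of $h\wedge L$, then $h$ is a multiple of $L$ modulo $i$, so $i$ divides $q(h)$. As $a$ divides $q(h)i$, it divides $q(h)^2$. It follows that
$$q(h)^{-1}\leq d'/d\leq q(h)\quad\text{and}\quad q(L,L')=2d^2/a\geq2d^2/q(h)^2.$$

For a uniruled divisor $D$ that is vertical for $f$, set $w_D=L'\cdot R_D$. If $D$ is vertical for $f'$, set $w_D=L\cdot R_D$. In both cases $w_D\geq q(L,L')/|\mathrm{disc}\,\Lambda|$. As $d$ can be taken arbitrarily large, we may assume that
\begin{equation}\label{large}
w_D>4(n+2)\,q(h)\quad\text{for all such $D$.}
\end{equation}

Such a divisor $D$ is horizontal for the other fibration. Let $\delta\geq2n\geq n+2$ be the degree of the discriminant of that fibration. By Lemma \ref{free}, a leaf of $D$ has at least $(\delta-n-1)w_D$ distinct points over this discriminant. So it has at least $w_D/(n+2)$ distinct points over one of its components.

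Passing from $D$ to the preimage of this component, and repeating, we reach a cycle of distinct divisors $D_i$, indexed by $i\in\Z/r$ with $r$ even. They are alternately vertical for $f$ and for $f'$. Writing $R_i$ and $w_i$ for $R_{D_i}$ and $w_{D_i}$, a leaf of $D_i$ has $c_i\geq w_i/(n+2)$ distinct points on $D_{i+1}$.

\smallskip
\emph{Step 3. The class of the tree.} Set $y_i=td'/w_i$ if $D_i$ is vertical for $f$, and $y_i=td/w_i$ otherwise. Pairing with $L$ and $L'$ shows that $\sum y_i\bar R_i=(rt/2)h$. For $t>0$ sufficiently divisible, the $y_i$ are integers and
$$\sum y_iR_i=k_1\gamma\quad\text{in $H_2(X,\Z)$, with $\ell$ dividing $k_1$.}$$
By \eqref{large}, we have $c_i-2\geq w_i/(2n+4)\geq2$ and $y_{i+1}<(c_i-2)y_i$.

The quotient of $G$ by the $R_i$ has rank $1$. Vertical leaves of fibrations lying on the two sides of the plane $\langle L,L'\rangle$ give elements of both signs in it. So the classes of leaves generate this quotient as a monoid. By \eqref{inG}, we can write
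$$k_0\gamma=R_{E_1}+\dots+R_{E_J}+\sum a_iR_i,$$
where $a_i\in\Z$ and the $E_j$ are uniruled divisors, not necessarily distinct, that are not among the $D_i$. For $b\gg0$, the integers $x_i=a_i+by_i$ satisfy
$$x_i>J\quad\text{and}\quad x_{i+1}\leq(c_i-2)x_i.$$
The class $\sum R_{E_j}+\sum x_iR_i$ equals $(k_0+bk_1)\gamma$, and $k_0+bk_1$ is prime to $\ell$.

\smallskip
\emph{Step 4. The tree.} Each $E_j$ meets the leaves of $D_{i(j)}$ for some $i(j)\in\{1,2\}$, because $L+L'$ is ample. Start with a leaf of $D_1$, and add leaves one at a time using Lemma \ref{meet}(i), according to two rules.
\begin{itemize}
\item When the $j$-th leaf of $D_{i(j)}$ is added, attach a leaf of $E_j$ to it. If the point of attachment is already a node, insert a contracted component there.
\item If there are fewer than $x_{i+1}$ leaves of $D_{i+1}$, and a leaf of $D_i$ has an unused point on $D_{i+1}$, attach a leaf of $D_{i+1}$ at this point.
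\end{itemize}
The result is a tree of leaves. Suppose that the process stops with $z_i\leq x_i$ leaves of $D_i$. Each of them had at least $c_i-2$ points available for the second rule. So, for each $i$, either $z_{i+1}=x_{i+1}$ or $z_{i+1}\geq(c_i-2)z_i\geq2z_i$.

The second alternative cannot hold all around the cycle, since $z_1\geq1$. Hence $z_i=x_i$ for some $i$. This forces $z_{i+1}=x_{i+1}$, and so equality holds for all $i$. The tree has class $(k_0+bk_1)\gamma$, and the proof is complete.
\end{proof}

\section{A fourfold for which the integral Hodge conjecture fails}\label{quotient}

We end with a variant of the degeneration argument of \cite{BO}.

\begin{proof}[Proof of Proposition \ref{fourfold}]
Let $K$ be a projective $K3$ surface with a fixed point free involution $\varepsilon$. Let $R\to\bP^1$ be a rational elliptic surface with a section and with nodal singular fibres. Let $u$ be a coordinate on $\bP^1$ such that the fibre $E$ over $u=0$ is smooth. Let $R_t$ be the base change of $R$ by the double cover $z^2=u^2-t$. For small $t\neq0$, it is a $K3$ surface, and $R_0$ is the union of two copies of $R$ along $E$. Set
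$$X_t=(K\times R_t)/(\varepsilon,-1),$$
where $-1$ is the fibrewise inversion. Both involutions act by $-1$ on holomorphic $2$-forms. For small $t\neq0$, the fourfold $X_t$ therefore has trivial canonical bundle, fundamental group $\Z/2$, and $H^i(X_t,\sO)=0$ for $0<i<4$. In particular, $\Hdg(X_t)=H_2(X_t,\Z)$.

The special fibre $X_0$ has two components, which meet along $W=(K\times E)/(\varepsilon,-1)$. Since $\pi_1(W)=H_1(E,\Z)\rtimes\Z/2$, the group $H_1(E,\Z/2)$ injects into $H_1(W,\Z)$. Compose specialization with the Mayer--Vietoris boundary map:
$$\partial:H_2(X_t,\Z)\to H_2(X_0,\Z)\to H_1(W,\Z).$$
If $t$ is very general, every curve in $X_t$ specializes to a curve in $X_0$, by the countability and properness of the components of the relative Hilbert scheme. Each component of the limit lies in a component of $X_0$. So $\partial$ vanishes on algebraic classes.

Now let $a\in H_1(E,\Z)$ be the vanishing cycle of a nodal fibre of $R$, which is primitive. The two copies of its Lefschetz thimble form a sphere in $R_0$, which deforms to a sphere in $R_t$. The map $\partial$ sends the image of this sphere in $X_t$ to the class of $a$, which is nonzero in $H_1(W,\Z)$. This sphere is thus a non-algebraic integral Hodge class.
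\end{proof}

\end{document}
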